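\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hyp}{\mathfrak{H}^3}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\av}[1]{|\!|\!|#1|\!|\!|}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}

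\title[Linear growth of the first Betti number]{Linear growth of the first Betti number of arithmetic hyperbolic 3-manifolds over a skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an expansion property for the homology of totally geodesic surfaces in congruence covers of arithmetic hyperbolic $3$-manifolds, and we use it to construct a skew field $D$ of characteristic zero. The outcome is the following theorem. If $\Gamma\subset\SL_2(\bbC)$ is an arithmetic lattice of the simplest type, cocompact or not, then there is a finite dimensional representation $W$ of $\Gamma$ over such a skew field with
\[ \dim_D H_1(\Gamma',W)\geq[\Gamma:\Gamma'] \]
for every congruence subgroup $\Gamma'\subseteq\Gamma$. Hence L\"uck's approximation theorem fails for hyperbolic $3$-manifolds when the coefficients are allowed to be non-commutative, and the number of generators of $\Gamma'$ grows linearly with the index.
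\end{abstract}

\maketitle

\section{Introduction}

\subsection{The first Betti number in congruence covers}
Let $\Gamma\subset\SL_2(\bbC)$ be an arithmetic lattice. By a \emph{tower} we mean a decreasing sequence $\{\Gamma_i\}_i$ of finite index normal subgroups with trivial intersection. L\"uck's approximation theorem \cite{Lueck} shows that $b_1(\Gamma_i)/[\Gamma:\Gamma_i]$ tends to the first $L^2$-Betti number of $\Gamma$, which is zero. How large the first Betti number of a congruence subgroup can be is an old problem. Kionke and Schwermer \cite{KS} used Lefschetz numbers to obtain congruence towers with $b_1(\Gamma_i)\gg[\Gamma:\Gamma_i]^{1/2}$ for a class of cocompact groups, and they observed that the cusps give the exponent $2/3$ for Bianchi groups. In the other direction, Calegari and Emerton \cite{CE} proved upper bounds with an exponent less than $1$ in $p$-adic towers.

The same question can be asked with coefficients. Let $D$ be a skew field. A \emph{representation of $\Gamma$ over $D$} is a finite dimensional left $D$-vector space $W$ with a $D$-linear right action of $\Gamma$. For $\Gamma'\subseteq\Gamma$ we put
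\[ b_1(\Gamma',W):=\dim_D H_1(\Gamma',W). \]
Such invariants are known as agrarian Betti numbers (cf.\ \cite{HK}).

The known results say that coefficients do not disturb the sublinear growth. If $D$ is commutative of characteristic zero, then $b_1(\Gamma_i,W)/[\Gamma:\Gamma_i]\to0$ in every tower, by work of Jaikin-Zapirain \cite{JZ} and of Boschheidgen and Jaikin-Zapirain \cite{BJ}. Recently Chen \cite[Lemma 3.3, Cor.~A.1]{Chen} proved an approximation theorem for virtually RFRS groups which allows arbitrary coefficients, provided the limit is taken over \emph{all} finite index subgroups. We show that congruence subgroups behave in the opposite way.

\subsection{The groups}\label{ssGroups}
Let $F$ be a totally real number field and let $E/F$ be a quadratic extension with exactly one complex place. Let $Q_0$ be a quaternion algebra over $F$ such that $Q:=Q_0\otimes_FE$ ramifies at all real places of $E$. The arithmetic subgroups $\Gamma\subset\SL_1(Q)$ are the arithmetic lattices \emph{of the simplest type} in $\SL_2(\bbC)$. If $Q$ is a division algebra, they are the cocompact groups of the main theorem of \cite{KS}. Otherwise $F=\bbQ$, and they are commensurable with Bianchi groups.

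Fix an order $\Lambda\subset Q$, and let $\Gamma(m)$ be the principal congruence subgroup of level $m\geq 1$ in $\SL_1(\Lambda)$. A \emph{congruence subgroup} of $\Gamma$ is a subgroup containing some $\Gamma\cap\Gamma(m)$.

\subsection{The main result}

\begin{theorem*}
Let $\Gamma\subset\SL_1(Q)$ be an arithmetic group. There are a skew field $D$, whose centre contains $\bbC$, and a representation $W$ of $\Gamma$ over $D$ such that
\[ b_1(\Gamma',W)\geq[\Gamma:\Gamma'] \]
for every congruence subgroup $\Gamma'\subseteq\Gamma$.
\end{theorem*}

The representation does not depend on $\Gamma'$, and there is no condition on the level. The order of growth is the largest possible, since $b_1(\Gamma',W)\leq d(\Gamma')\dim_DW$, where $d(\Gamma')\ll[\Gamma:\Gamma']$ is the minimal number of generators.

By virtual fibering, the same $W$ has sublinear first Betti numbers in another tower. So the approximation theorem is false over skew fields of characteristic zero. The theorem also gives $d(\Gamma')\gg[\Gamma:\Gamma']$ for congruence subgroups. Thus the rank gradient of $\Gamma$ depends on the tower, and by a theorem of Ab\'ert and Nikolov \cite{AN} the group $\Gamma$ does not have fixed price (see Corollary \ref{corRank}).

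The theorem does not determine the growth of the ordinary Betti number $b_1(\Gamma')$, and it says nothing in positive characteristic. By the results quoted above, $D$ has infinite dimension over its centre.

The proof has two parts. We cut a congruence cover along disjoint totally geodesic surfaces, called walls. As in the work of Millson \cite{Millson} and Lubotzky \cite{Lub}, this gives a homomorphism to a free group. The relations which the complement imposes on the homology of the walls form an eigenspace of a unitary involution. In deep covers this involution approaches an explicit operator of the kind studied by Bergman and Schiffer \cite{BS}. Together with property $(\tau)$, this shows that small families of subspaces in the homology of the walls expand (Theorem \ref{thmExpansion}). Deducing the expansion of subspaces from a spectral gap is an idea of Lubotzky and Zelmanov \cite{LZ}, and our choice of metrics follows Kempf and Ness \cite{KN} and Forster \cite{Forster}.

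The second part turns expansion into a skew field (Theorem \ref{thmSkewField}). The generic dimension of a module over a free group can be expressed as a maximum of Euler characteristics (cf.\ \cite{Schofield}, \cite{Friedman}). We modify this formula, in the spirit of Hrushovski's predimension constructions \cite{Hru}, by adding a term which counts approximate copies of the expanding modules. Expansion makes the modified formula a Sylvester rank function with integer values, and such functions come from skew fields.

\subsection{Outline}
Section \ref{secWalls} introduces the walls and the covers. In Section \ref{secLimit} we determine the limit of the involution mentioned above. Section \ref{secEstimates} contains the expansion estimate, and Section \ref{secSkew} the construction of the skew field. The main theorem is deduced in Section \ref{secApplication}. A lemma on Hermitian metrics is proved in the appendix, Section \ref{secAppendix}.

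\specialsection*{Notation}

\subsection*{} (1) The Hilbert--Schmidt norm and the trace norm are denoted by $\|\cdot\|_2$ and $\|\cdot\|_1$. Projections are orthogonal. For a measurable set $A$ we write $1_A$ for multiplication by its characteristic function. A subscript on $\tr$ indicates the space over which a trace or partial trace is taken.

\subsection*{} (2) Differential forms are complex valued. Except for $W$, the representations used as coefficients are complex and finite dimensional, and we identify them with local systems.

\section{Quadratic forms and walls}\label{secWalls}

\subsection{}\label{ssTau}
Let $x\mapsto x^*$ be the tensor product of the conjugation on $Q_0$ and the non-trivial automorphism of $E/F$. Put $V:=\{x\in Q\mid x^*=x\}$. For a suitable sign, $f=\pm\nrd$ is a quadratic form on the $F$-space $V$ which has signature $(3,1)$ at one real place $v_0$ and is definite at the others. The action $g\cdot x=gxg^*$ identifies $\SL_1(Q)$, as a group over $F$, with the spin group of $f$ (cf.\ \cite[Ch.~10]{MR}). Write $f(x)=\langle x,x\rangle$. We realize $\Hyp$ as one sheet of the hyperboloid $f=-1$ at $v_0$. Let $O^+$ be the group of isometries of $V$ which preserve this sheet.

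For an $\cO_F$-lattice $L\subset V$ and an integer $m\geq3$ put
\[ O^+(L,m):=\{\gamma\in O^+\mid(\gamma-1)L\subseteq mL\}. \]
This is a torsion-free subgroup of $\SO(f)$. An arithmetic subgroup of $\SO(f)$ is called a \emph{congruence group} if it contains the image of some $\Gamma(m)$; the groups $O^+(L,m)$ are examples. A \emph{congruence representation} is one whose kernel is a congruence group.

We use property $(\tau)$ in the following form (see \cite{Clozel}). For a congruence group with a finite generating set $\Sigma$ there is a constant $C$ such that
\begin{equation}\label{eqTau}
\|\beta-\bar\beta\|\leq C\max_{\gamma\in\Sigma}\|\gamma\beta-\beta\|
\end{equation}
for every vector $\beta$ in every unitary congruence representation. Here $\bar\beta$ is the projection of $\beta$ to the invariants.

\subsection{Walls}
Fix a lattice $L$ with $\langle L,L\rangle\subseteq\cO_F$. Choose $v\in L$ such that $f(v)>0$ at $v_0$ and $v^\perp$ is anisotropic. This is clearly possible if $f$ is anisotropic. Otherwise $F=\bbQ$, and $f$ is the sum of a hyperbolic plane and a positive binary form. By Witt cancellation it then suffices that $f(v)$ is not represented by the binary form over $\bbQ$.

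Put $\Gamma_0:=O^+(L,m_0)$ and $\cV:=\pm\Gamma_0v$. For $u\in\cV$ let $\Pi_u\subset\Hyp$ be the plane $\langle\cdot,u\rangle=0$. The half-space $\langle\cdot,u\rangle>0$ meets the sphere at infinity in an open disc $\Omega_u$.

\begin{lemma}
If $m_0$ is large, then the planes attached to distinct vectors $u,u'\in\Gamma_0v$ have positive distance.
\end{lemma}
\begin{proof}
The number $t=f(u-u')=2f(v)-2\langle u,u'\rangle$ lies in $m_0^2\cO_F$. It is not zero, since otherwise $u-u'$ would be an isotropic vector in $u^\perp$. At the real places other than $v_0$ we have $|t|\leq4|f(v)|$. Taking the norm of $t$ shows that $|t|>4f(v)$ at $v_0$ for large $m_0$. Hence $|\langle u,u'\rangle|>f(v)$.
\end{proof}

We fix such an $m_0$. The stabilizer of $v$ is cocompact on $\Pi_v$, because $v^\perp$ is anisotropic. So the planes $\Pi_u$ are the lifts of a closed, embedded, two-sided surface in $M_0:=\Gamma_0\backslash\Hyp$. We call the components of their complement \emph{regions}. We regard $\Pi_u$ as a boundary plane of the adjacent region on its negative side, and we give it the boundary orientation.

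Write $u\sim u'$ if $u\neq u'$ and these regions coincide. Then $\Omega_u$ and $\Omega_{u'}$ have disjoint closures. The end point on $\Pi_u$ of the common perpendicular of the two planes is called a \emph{foot} of $u$. No region is a half-space, since $\Gamma_0$ is a lattice. Therefore every $u$ has a foot, and applying its stabilizer gives infinitely many.

\subsection{Covers and labels}
Let $L_0$ be the $\cO_F$-span of $\cV$. As $\Gamma_0$ acts irreducibly on $V$, there is an integer $m_1\geq 1$ with $m_1L\subseteq L_0$. For $n\geq1$ put
\[ \Gamma_n:=O^+(L_0,m_0m_1n),\qquad G_n:=\Gamma_0/\Gamma_n,\qquad g_n:=|G_n|,\qquad M_n:=\Gamma_n\backslash\Hyp. \]
The choice of $m_1$ ensures that $\Gamma_n\subseteq\Gamma_0$, and this subgroup is normal. A non-trivial element lies in only finitely many $\Gamma_n$. The \emph{label} $\ell(u)$ of $u\in\cV$ at level $n$ is its class in $L_0/m_0m_1nL_0$. Two given distinct vectors have distinct labels for large $n$.

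A \emph{path} is a sequence $\pi=(u_0,\dots,u_k)$ in $\cV$, with $k\geq1$, such that for each $i$ either $u_i\sim u_{i-1}$ or $u_i=-u_{i-1}$. Any two vectors are joined by a path. We call $\pi$ \emph{generating} if the $u_i$ generate $L_0$. Such a path has at least one step of the first kind, and $G_n$ acts freely on the orbit of its sequence of labels $\ell(\pi)$.

\begin{lemma}\label{lemRigid}
Let $\pi$ be a generating path, and let $\pi'\notin\Gamma_0\pi$ be a path of the same length. Then $\ell(\pi')\notin G_n\ell(\pi)$ for large $n$.
\end{lemma}
\begin{proof}
Suppose the contrary. Then $\langle u_i',u_j'\rangle\equiv\langle u_i,u_j\rangle$ modulo infinitely many $n$. So the Gram matrices agree, and $\pi'=g\pi$ for an isometry $g$ of $V$.

Consider a step $u_{i-1}\sim u_i$; then also $u'_{i-1}\sim u_i'$. If $g$ exchanged the two sheets, $-g$ would map the disjoint discs $\Omega_{u_{i-1}},\Omega_{u_i}$ to the overlapping discs $\Omega_{-u'_{i-1}},\Omega_{-u_i'}$. Hence $g\in O^+$. Now choose $n$ and $\gamma\in\Gamma_0$ with $\ell(\pi')=\ell(\gamma\pi)$. Since $\pi$ is generating, $\gamma^{-1}g\in\Gamma_n$. Thus $g\in\Gamma_0$, a contradiction.
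\end{proof}

\subsection{Diagrams}\label{ssDiagrams}
Let $S_e$, $e\in\cE_n$, be the components of the image of the planes in $M_n$. These are the \emph{walls}. Cut $M_0$ along its wall and, if there are cusps, remove small cusp neighbourhoods. Let $N_0$ be the resulting compact manifold and let $N_n$ be the corresponding $G_n$-cover. Both may be disconnected.

A \emph{diagram} $Z$ of level $n$ consists of finite dimensional complex vector spaces $Z_\circ$ and $Z_e$ ($e\in\cE_n$), together with linear maps $i_e^+,i_e^-:Z_e\to Z_\circ$. Diagrams form an abelian category. The functions
\[ |Z|:=\sum_e\dim Z_e,\qquad\chi(Z):=\dim Z_\circ-|Z| \]
are additive on short exact sequences.

A representation $U$ of $\Gamma_n$ defines a diagram $X(U)$ by
\[ X(U)_\circ:=H_1(N_n,U),\qquad X(U)_e:=H_1(S_e,U), \]
where the maps come from the two sides of $S_e$. Congruence representations are semisimple, so the additive functor $X$ is exact on them. For a subdiagram $A\subseteq X(U)$ and a subrepresentation $U'\subseteq U$ we put
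\[ A_{U'}:=A\cap X(U'), \]
and we regard $A/A_{U'}$ as a subdiagram of $X(U/U')$. The union of the walls has Euler characteristic at most $-2g_n$. Therefore
\begin{equation}\label{eqSize}
|X(U)|\geq2g_n\dim U.
\end{equation}

\section{Harmonic forms on the walls}\label{secLimit}

Throughout this section $n$ tends to infinity through an infinite set of integers. For each $n$ we are given an arbitrary unitary representation $U_n$ of $\Gamma_n$, of dimension $s_n\geq1$.

\subsection{Local convergence}
Let $\Pi$ be the disjoint union of the $\Pi_u$, $u\in\cV$. Each geometric plane occurs twice in $\Pi$. Let $\cK$ be the Hilbert space of square integrable $1$-forms on $\Pi$. Let $\cH=\bigoplus_u\cH_u$ be the subspace of harmonic forms, and let $p$ be the projection onto it. We write $1_u$ for $1_{\Pi_u}$. The equalities $\Pi_u=\Pi_{-u}$ define a unitary involution $\tau$ of $\cH$, which we extend by zero to $\cK$.

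The surface $\Gamma_n\backslash\Pi$ is the boundary of $N_n$ with the tori omitted. Using $U_n$-valued forms on this surface we define $\cK_n$, $\cH_n$, $p_n$ and $\tau_n$ in the same way. For a label $\lambda$, let $1_\lambda$ be the projection given by the components with label $\lambda$.

Fix a relatively compact fundamental domain $\cF\subset\Pi_v\sqcup\Pi_{-v}$ for $\Gamma_0$. Choose sets $T_n$ of representatives for $G_n$ such that each element of $\Gamma_0$ lies in $T_n$ for large $n$. Regard an element of $\cK_n$ as an equivariant form on $\Pi$, pull it back by $x\in\Gamma_0$, and restrict it to $T_n\cF$. This defines an isometry $\iota_x:\cK_n\to\cK\otimes U_n$. For an operator $Y$ on $\cK_n$ put $Y^x:=\iota_xY\iota_x^*$.

A \emph{family} $Y$ consists of operators $Y^x$ on $\cK\otimes U_n$, given for all $n$ and all $x\in T_n$. A sequence of operators on the spaces $\cK_n$ defines a family. So does an operator $y$ on $\cK$, through $y\otimes1$. We put
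\[ \av{Y}^2:=\frac1{s_ng_n}\sum_{x\in T_n}\|Y^x\|_2^2, \]
suppressing the dependence on $n$. Thus $\av{y}=\|y\|_2$. If $Y$ is an operator on $\cK_n$ and $\gamma\in T_n$, then
\begin{equation}\label{eqAverage}
\av{Y1_{\gamma\cF}}^2=\frac{\|Y\|_2^2}{s_ng_n}.
\end{equation}

We write $Y\to y$ if the operator norms are uniformly bounded and $\av{(Y-y)\xi}\to0$ for every $\xi\in\cK$. Here $\xi$ is viewed as an operator $\bbC\to\cK$. It suffices to test a dense set of vectors, and the same limit then holds with any Hilbert--Schmidt operator in place of $\xi$. This convergence is compatible with products. By \eqref{eqAverage}, projections of rank $o(s_ng_n)$ converge to $0$. Finally,
\begin{equation}\label{eqUpgrade}
Y\to y\ \text{ and }\ \limsup\av{Y}\leq\|y\|_2<\infty\quad\Longrightarrow\quad\av{Y-y}\to0.
\end{equation}
Indeed, for a projection $q$ of finite rank we have $\av{(Y-y)q}\to0$. Consequently $\limsup\av{Y(1-q)}\leq\|y(1-q)\|_2$, and this can be made arbitrarily small.

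The following lemma is a variant of Kazhdan's theorem on Bergman kernels \cite{Kazhdan}.

\begin{lemma}\label{lemBergman}
We have $p_n\to p$, $\tau_n\to\tau$ and $\av{(p_n-p)1_\cF}\to0$.
\end{lemma}
\begin{proof}
The operator $\bar p_n:=(s_ng_n)^{-1}\sum_x\tr_{U_n}(p_n^x)$ is a positive contraction of $\cK$. On a given compact set, and for large $n$, its kernel is harmonic in both variables. The kernel is bounded independently of $n$ by the mean value inequality. Hence every subsequence has a further subsequence which converges to a positive contraction $p'$, both weakly and in the sense of locally uniform convergence of kernels.

The operator $p'$ annihilates $d\varphi$ and $*d\varphi$ for compactly supported $\varphi$, so $p'\leq p$. The $L^2$-harmonic $1$-forms on the hyperbolic plane have density $1/2\pi$. By the Gauss--Bonnet formula we obtain, for every $\gamma\in\Gamma_0$,
\[ \tr(1_{\gamma\cF}\,p'1_{\gamma\cF})=\lim\frac{\dim\cH_n}{s_ng_n}\geq\frac{\area\cF}{2\pi}=\tr(1_{\gamma\cF}\,p1_{\gamma\cF}). \]
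Thus $p'=p$ and $\av{p_n1_\cF}\to\|p1_\cF\|_2$. It follows that
\[ \av{(p_n-p)\xi}^2=(\bar p_n\xi,\xi)-2\operatorname{Re}(\bar p_n\xi,p\xi)+\|p\xi\|^2\longrightarrow0. \]
The assertion on $\tau_n$ is now clear, and the last one follows from \eqref{eqUpgrade}.
\end{proof}

\subsection{The model operator}\label{ssModel}
An element $\xi\in\cH_u$ is the differential of a harmonic function with finite Dirichlet integral. It is determined by the boundary values of this function on the circle $\partial\Omega_u$. Extend these boundary values harmonically to both discs bounded by the circle, and call the resulting function on the sphere $\hat\xi$. For $u'\sim u$ let $\theta_{u'u}\xi\in\cH_{u'}$ be the form with boundary values $\hat\xi|_{\partial\Omega_{u'}}$.

To compute this operator, choose a coordinate on the sphere with $\Omega_u=\{|\zeta|>1\}$ and $\Omega_{u'}=\{|\zeta|<r\}$, where $0<r<1$. Then $\theta_{u'u}$ multiplies the boundary function $e^{ij\arg\zeta}$ by $r^{|j|}$.

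For $z\in\Pi_u$ and $j\geq1$, let $q_u(z,j)$ be the projection onto the span of $d(w^j)$ and $d(\bar w^j)$, where $w$ is a conformal map of $\Pi_u$ onto the unit disc with $w(z)=0$. For fixed $z$, the sum of these projections is the projection onto $\cH_u$. If $z,z'$ are the ends of the common perpendicular of $\Pi_u$ and $\Pi_{u'}$, the computation gives
\begin{equation}\label{eqSingular}
\theta_{u'u}=\sum_{j\geq1}r^j\omega_j,\qquad\omega_j^*\omega_j=q_u(z,j),\qquad\omega_j\omega_j^*=q_{u'}(z',j).
\end{equation}
In particular, $\theta_{u'u}$ is an injective Hilbert--Schmidt operator with adjoint $\theta_{uu'}$. A function $e^{ij\arg\zeta}$ extends holomorphically to one of the discs $\Omega_u,\Omega_{u'}$ and antiholomorphically to the other. Hence $\theta_{u'u}$ anticommutes with the Hodge star.

\subsection{The involution attached to $N_n$}
Let $R_n\subseteq\cH_n$ be the image of the restriction map $H^1(N_n,U_n)\to H^1(\Gamma_n\backslash\Pi,U_n)=\cH_n$. Let $\theta_n$ be the operator which is $1$ on $R_n$, is $-1$ on $\cH_n\ominus R_n$, and is $0$ on $\cH_n^\perp$.

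\begin{proposition}\label{propLimit}
We have $\theta_n\to\theta$, where $\theta=\theta p$ is a unitary involution on $\cH$. Its block $1_{u'}\theta1_u$ is $\theta_{u'u}$ if $u'\sim u$, and is zero otherwise.
\end{proposition}
\begin{proof}
Let $\tilde N$ be the disjoint union of the closed regions, with the horoballs over the cusp neighbourhoods removed. Lift a triangulation of $N_0$ to $\tilde N$. We use the above notion of convergence for cochains as well.

We first show that the projections $\kappa_n$ onto the $1$-cocycles of $N_n$ with values in $U_n$ converge to the projection onto the square summable cocycles of $\tilde N$. Let $d_n$ and $d$ be the coboundary maps on $1$-cochains. Then $\varphi(d_n^*d_n)\to\varphi(d^*d)$ for polynomials $\varphi$, and hence for continuous functions. By \eqref{eqAverage} it remains to show that the number $\nu_n(\epsilon)$ of eigenvalues of $d_n^*d_n$ in $(0,\epsilon]$ satisfies
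\[ \lim_{\epsilon\to0}\limsup_n\frac{\nu_n(\epsilon)}{s_ng_n}=0. \]
These eigenvalues also occur in the Laplacian on $2$-cochains. Its normalized spectral measures converge weakly to the $L^2$-spectral measure, since each moment is eventually constant. The limit has no atom at $0$, because the components of $N_0$ are irreducible with infinite fundamental group and so have vanishing second $L^2$-Betti number \cite[Thm.~0.1]{LL}. This proves the claim.

Now let $\xi\in\cH_u$ have smooth boundary values. Then $\hat\xi$ is Lipschitz on the sphere. Extend it to a Euclidean Lipschitz function on the closed Poincar\'e ball with centre $o$. Let $c$ be the coboundary of this function on the component of $\tilde N$ containing $\Pi_u$, and let $c$ be zero on the other components.

The stabilizer $\Delta$ of this component acts cocompactly on it. For a fixed edge, the value of $c$ on its translate by $\gamma\in\Delta$ is $O(e^{-\operatorname{dist}(o,\gamma o)})$. The limit set of $\Delta$ misses $\Omega_u$, so its Poincar\'e series converges at the exponent $2$. Hence $c$ is a square summable cocycle.

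On a boundary plane, the Whitney form of $c$ is the differential of a function of finite energy which extends continuously to the circle at infinity, with boundary values $\hat\xi$. By Dirichlet's principle, the harmonic projection of the Whitney form of $c|_\Pi$ is therefore
\[ \xi+\theta\xi\in\cH,\qquad\text{where }\theta\xi:=\sum_{u'\sim u}\theta_{u'u}\xi. \]
On $N_n$, compose $\kappa_n$, the Whitney map on $\Gamma_n\backslash\Pi$, and $p_n$. The composite takes values in $R_n$, and each factor converges. We conclude that
\[ \av{(\theta_n-1)(\xi+\theta\xi)}\to0. \]

Let $R_n'\subseteq R_n$ come from the classes which vanish on the boundary tori. The number of tori is $o(g_n)$, since the orders of the images of the cusp groups in $G_n$ tend to infinity. So the projection onto $R_n\ominus R_n'$ converges to $0$. By Stokes' theorem, $*R_n'$ is orthogonal to $R_n$. Since $*(\xi+\theta\xi)=*\xi-\theta{*\xi}$, and since $*$ permutes the forms with smooth boundary values, we also obtain
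\[ \av{(\theta_n+1)(\xi-\theta\xi)}\to0. \]
Adding the two relations gives $\av{\theta_n\xi-\theta\xi}\to0$. The forms $\xi$ under consideration span a dense subspace of $\cH$. The proposition now follows from $\theta_n=\theta_np_n$, $\theta_n^*=\theta_n$, $\theta_n^2=p_n$ and Lemma \ref{lemBergman}.
\end{proof}

For $u\in\cV$, the family $x\mapsto(1_{\ell(xu)})^x$ converges to $1_u$, because labels eventually separate vectors. We denote this family by $1_u'$.

\begin{corollary}\label{corDiagonal}
We have $\sum_\lambda\|1_\lambda\theta_n1_\lambda\|_2^2=o(s_ng_n)$.
\end{corollary}
\begin{proof}
The sum equals $s_ng_n\sum_{u=\pm v}\av{1_u'\theta_np_n1_\cF1_u}^2$. By Lemma \ref{lemBergman} we may replace $p_n1_\cF$ by the Hilbert--Schmidt operator $p1_\cF$. Now use $1_u\theta1_u=0$.
\end{proof}

\subsection{Operators attached to paths}
Let $\pi=(u_0,\dots,u_k)$ be a path. Put $A_i=\theta$ if $u_i\sim u_{i-1}$, and $A_i=\tau$ otherwise. Let $A_{i,n}$ be $\theta_n$ or $\tau_n$ accordingly. For a sequence of labels $\boldsymbol\lambda=(\lambda_0,\dots,\lambda_k)$ define
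\[ y_\pi:=1_{u_k}A_k1_{u_{k-1}}\cdots A_11_{u_0},\qquad
Y_{\boldsymbol\lambda}:=1_{\lambda_k}A_{k,n}1_{\lambda_{k-1}}\cdots A_{1,n}1_{\lambda_0}. \]
Let $Y_\pi$ be the family $x\mapsto(Y_{\ell(x\pi)})^x$. We have shown that $Y_\pi\to y_\pi$. For generating paths more is true.

\begin{lemma}\label{lemPath}
If $\pi$ is generating, then $\av{Y_\pi-y_\pi}\to0$.
\end{lemma}
\begin{proof}
The operators $A_{i,n}$ and $A_i$ are unitary on harmonic forms. Hence, for every $x\in G_n$,
\[ \sum_{\boldsymbol\lambda}\|Y_{\boldsymbol\lambda}1_{x\cF}\|_2^2=\|p_n1_{x\cF}\|_2^2,\qquad
\sum_{\pi'}\|y_{\pi'}1_\cF\|_2^2=\|p1_\cF\|_2^2. \]
Here $\pi'$ runs over the paths whose steps are of the same kinds as those of $\pi$. Let $\mathcal T$ be a finite set of such paths outside $\Gamma_0\pi$. For large $n$ their sequences of labels are distinct, and by Lemma \ref{lemRigid} they lie outside $G_n\ell(\pi)$. Therefore
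\[ \av{Y_\pi}^2=\frac1{s_ng_n}\sum_{x\in G_n}\ \sum_{\boldsymbol\lambda\in G_n\ell(\pi)}\|Y_{\boldsymbol\lambda}1_{x\cF}\|_2^2
\leq\av{p_n1_\cF}^2-\sum_{\pi'\in\mathcal T}\av{Y_{\pi'}1_\cF}^2. \]
From $Y_{\pi'}\to y_{\pi'}$ we get $\liminf\av{Y_{\pi'}1_\cF}\geq\|y_{\pi'}1_\cF\|_2$. Letting first $n$ and then $\mathcal T$ grow, we find
\[ \limsup\av{Y_\pi}^2\leq\sum_{\gamma\in\Gamma_0}\|y_{\gamma\pi}1_\cF\|_2^2=\|y_\pi\|_2^2. \]
The claim follows from \eqref{eqUpgrade}.
\end{proof}

\section{Estimates}\label{secEstimates}

\subsection{} This section is devoted to the following expansion property. It is essential that it holds for all congruence representations at once.

\begin{theorem}\label{thmExpansion}
There is a constant $0<\delta\leq1$ such that the following holds for all large $n$, with $a:=\delta g_n$. Let $U$ be a congruence representation of $\Gamma_n$, and let $B\subseteq X(U)$ be a subdiagram with
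\[ |B|\geq a\dim U\qquad\text{and}\qquad|B_{U'}|\leq2a\dim U'\ \text{ for all }U'\subseteq U. \]
Then $\chi(B)\geq\dim U$.
\end{theorem}

We begin by choosing $\delta$. Let $\cQ$ be the set of all projections $q_u(z,j)$ where $z$ is a foot of $u$. Fix $q_0\in\cQ$. Choose a projection $q_0'$ onto a two-dimensional space of compactly supported forms with $\|q_0-q_0'\|_1\leq1/8$. Let $C_0$ be the number of translates $\gamma\cF$ which meet the supports of these forms, and put $\delta:=1/(48C_0)$.

Suppose that the theorem fails. For infinitely many $n$ we then have a congruence representation $U_n\neq0$ and a diagram $B\subseteq X(U_n)$ which satisfy the hypotheses, but with $\chi(B)<s_n=\dim U_n$. We shall derive a contradiction.

\subsection{An almost commuting projection}
Identify $H_1(\Gamma_n\backslash\Pi,U_n)$ with $\cH_n$ by taking the harmonic part of a cycle. This does not depend on the invariant metric on $U_n$. Let $\mathcal S\subseteq\cH_n$ be the direct sum of the spaces $B_e$, each placed on both sides of its wall. Then $\dim\mathcal S=2|B|$. Let $P$ be the projection onto $\mathcal S$. It commutes with $\tau_n$ and with all $1_\lambda$. By \eqref{eqAverage},
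\begin{equation}\label{eqMass}
\av{P1_\cF}^2=\frac{2|B|}{s_ng_n}\geq2\delta.
\end{equation}
Apply Lemma \ref{lemMetric} of the appendix with $c=4a$ and $c'=6a$. It provides an invariant metric on $U_n$ such that
\begin{equation}\label{eqBalanced}
\tr(Ph)\leq6\delta g_n\tr_{U_n}(h)\qquad\text{for all }h\geq0\text{ in }\End_{\Gamma_n}(U_n).
\end{equation}
We use the results of Section \ref{secLimit} with these metrics.

The kernel of the map $\cH_n\to H_1(N_n,U_n)$ is $\cH_n\ominus R_n$, and the projection onto it is $K=(p_n-\theta_n)/2$. The intersection of this kernel with $\mathcal S$ has dimension at most
\[ \tr\bigl((PKP)^2\bigr)=\tfrac12\tr P-\tfrac12\tr(P\theta_n)-\tfrac18\|[P,\theta_n]\|_2^2. \]
Since $B_\circ$ contains the image of $\mathcal S$, it follows that
\[ s_n>\chi(B)\geq\tfrac12\tr(P\theta_n)+\tfrac18\|[P,\theta_n]\|_2^2. \]
Now $\tr(P\theta_n)=\sum_\lambda\tr(P1_\lambda\theta_n1_\lambda)$ and $\|P\|_2^2\leq4\delta s_ng_n$. By Corollary \ref{corDiagonal} and the Cauchy--Schwarz inequality, $\tr(P\theta_n)=o(s_ng_n)$. Consequently
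\begin{equation}\label{eqCommute}
\|[P,\theta_n]\|_2^2=o(s_ng_n).
\end{equation}

\subsection{Localization}
Let $\cI$ be the set of Hilbert--Schmidt operators $y$ on $\cK$ with $\av{[P,y]}\to0$. This is a $*$-algebra, and it is closed in the Hilbert--Schmidt norm. We call two projections $q,q'$ \emph{linked} if $q=\omega^*\omega$ and $q'=\omega\omega^*$ for some $\omega\in\cI$. This is an equivalence relation on the projections in $\cI$.

\begin{lemma}\label{lemLinked}
The set $\cQ$ is contained in $\cI$, and any two of its elements are linked.
\end{lemma}
\begin{proof}
Let $\pi$ be a generating path with $k$ steps. Expand $[P,Y_{\boldsymbol\lambda}]$ by the Leibniz rule. Each term contains one block $1_{\lambda_i}[P,\theta_n]1_{\lambda_{i-1}}$. For a Hilbert--Schmidt operator $Y$ and a contraction $A$ we have $\sum_\lambda\|1_\lambda AY\|_2^2\leq\|Y\|_2^2$, and similarly on the right. Summing over the labels one at a time gives
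\[ \sum_{\boldsymbol\lambda}\|[P,Y_{\boldsymbol\lambda}]\|_2^2\leq k^2\|[P,\theta_n]\|_2^2. \]
The sequences $\ell(x\pi)$, $x\in T_n$, are distinct. So \eqref{eqCommute} implies $\av{[P,Y_\pi]}\to0$, and $y_\pi\in\cI$ by Lemma \ref{lemPath}.

Next let $\pi$ be any path with at least one step of the first kind, so that $y_\pi$ is Hilbert--Schmidt. Choose a generating path $\pi'$ with the same initial vector $u$, and put $y=y_{\pi'}^*y_{\pi'}$. This is a positive contraction, and it is injective on $\cH_u$. For $j\geq1$ the operator $y_\pi y^j$ belongs to a generating path. Hence $y_\pi=\lim_jy_\pi(1-(1-y)^j)$ lies in $\cI$.

In particular $\theta_{u'u}$ and $\tau\theta_{u'u}$ lie in $\cI$. By \eqref{eqSingular} and functional calculus, $q$ and $\tau q$ lie in $\cI$ for all $q\in\cQ$. Formula \eqref{eqSingular} also links $q_u(z,1)$ with $q_{u'}(z',1)$, where $z,z'$ are the two ends of a common perpendicular.

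Let $z\neq z'$ be feet of $u$. The range of $q_u(z',1)$ is spanned by the reproducing kernel at $z'$ and its complex conjugate, and $d(w^j)$ does not vanish at $z'$. In orthonormal bases, $q_u(z',1)q_u(z,j)$ is thus a diagonal matrix with entries $c,\bar c$, where $c\neq0$. Dividing by $|c|$ shows that these two projections are linked. As $u$ has infinitely many feet, all members of $\cQ$ belonging to $u$ are linked. In the same way $q_{-u}(z',1)\tau q_u(z,1)$ provides a link between $u$ and $-u$. The lemma follows, since any two vectors are joined by a path.
\end{proof}

\subsection{Conclusion of the proof}
For $q\in\cQ$ and $x\in\Gamma_0$ put
\[ \beta_q(x):=\tr_\cK(qP^xq)\in\End(U_n). \]
Then $0\leq\beta_q(x)\leq2$. Replacing $x$ by $\gamma x$, with $\gamma\in\Gamma_n$, conjugates $\beta_q(x)$ by $\gamma$. So $\beta_q$ is a vector in the representation of $\Gamma_0$ induced from $\End(U_n)$. This is a congruence representation, and it is unitary for the norm
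\[ \|\beta\|^2:=\frac1{s_ng_n}\sum_{x\in T_n}\|\beta(x)\|_2^2. \]

If $\omega$ links $q$ with $q'$, then $\beta_{q'}(x)-\beta_q(x)=\tr_\cK(\omega^*[P^x,\omega]q)$. This is a partial trace over a space of dimension two. Lemma \ref{lemLinked} therefore gives
\begin{equation}\label{eqSameSymbol}
\|\beta_q-\beta_{q'}\|\to0\qquad\text{for all }q,q'\in\cQ.
\end{equation}

Write $\beta:=\beta_{q_0}$ and fix $\gamma\in\Gamma_0$. On a given compact set, $P^{x\gamma}$ and $\gamma^{-1}P^x\gamma$ have the same kernel for large $n$. Hence $\beta(x\gamma)-\beta_{\gamma q_0\gamma^{-1}}(x)$ tends to zero in operator norm, uniformly in $x$. By \eqref{eqSameSymbol} the vectors $\beta$ are almost invariant. Property $(\tau)$, in the form \eqref{eqTau}, yields $\|\beta-\bar\beta\|\to0$. The invariant vector $\bar\beta$ is an element of $\End_{\Gamma_n}(U_n)$.

We claim that $0\leq\bar\beta\leq1/4$. Let $h\geq0$ be in $\End_{\Gamma_n}(U_n)$. The operator $\sum_{x\in T_n}\iota_x^*q_0'\iota_x$ is at most $C_0$ and commutes with $h$. By \eqref{eqBalanced},
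\[ 0\leq\tr_{U_n}(\bar\beta h)=\frac1{g_n}\sum_{x\in T_n}\tr\bigl(P^x(q_0\otimes h)\bigr)
\leq\tfrac18\tr_{U_n}(h)+\frac{C_0}{g_n}\tr(Ph)\leq\tfrac14\tr_{U_n}(h). \]
This proves the claim.

On the other hand, the compression $b=q_0P^xq_0$ is almost a projection, in the sense that
\[ \tr(b-b^2)=\|(1-q_0)P^xq_0\|_2^2\leq\|[P^x,q_0]\|_2^2. \]
A positive operator on $\bbC^2\otimes U_n$ is bounded by twice its block diagonal part. Hence $b\leq2\,(1\otimes\beta(x))$, and so $\tr(b^2)\leq2\|\beta(x)\|_2^2$. Put $t:=\av{Pq_0}^2=s_n^{-1}\tr\bar\beta$. Averaging over $x$, we obtain
\[ t\leq2\|\beta\|^2+o(1)=2\|\bar\beta\|^2+o(1)\leq t/2+o(1). \]
Thus $t\to0$.

By \eqref{eqSameSymbol} we now have $\av{Pq}\to0$ for all $q\in\cQ$. The ranges of these projections span a dense subspace of $\cH$. Hence $Pp\to0$, and in particular $\av{Pp1_\cF}\to0$. Since $P=Pp_n$, Lemma \ref{lemBergman} gives $\av{P1_\cF}\to0$. This contradicts \eqref{eqMass} and proves Theorem \ref{thmExpansion}. \qed

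\section{Construction of the skew field}\label{secSkew}

\subsection{}
We fix an $n$ for which Theorem \ref{thmExpansion} holds and $a>1$. In this section, representations are congruence representations of $\Gamma_n$, and diagrams have level $n$. The only facts we use about the functor $X$ are its exactness, the bound \eqref{eqSize} and Theorem \ref{thmExpansion}.

Let $\Phi$ be the free group on symbols $t_e$, $e\in\cE_n$. To a diagram $Z$ we attach the left $\bbC[\Phi]$-module
\[ \mathsf M(Z):=(\bbC[\Phi]\otimes Z_\circ)\big/\bigl\langle\,t_e\otimes i_e^+z-1\otimes i_e^-z\bigm| e\in\cE_n,\ z\in Z_e\,\bigr\rangle. \]

\begin{theorem}\label{thmSkewField}
There are a division algebra $D$ over $\bbC$ and a homomorphism of $\bbC$-algebras $\bbC[\Phi]\to D$ such that, for every congruence representation $U$,
\[ \dim_D\bigl(D\otimes_{\bbC[\Phi]}\mathsf M(X(U))\bigr)\geq\dim U. \]
\end{theorem}

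\subsection{Rank functions}
A \emph{rank function} for a ring $R$ assigns a non-negative \emph{integer} $\psi(Z)$ to each isomorphism class of finitely presented $R$-modules. It is required to be additive on direct sums and to satisfy
\[ \psi(Z_2)\leq\psi(Z)\leq\psi(Z_1)+\psi(Z_2) \]
for each exact sequence $Z_1\to Z\to Z_2\to0$. Up to normalization, these are the Sylvester module rank functions with bounded denominators. We need two classical results.

\begin{itemize}
\item[(A)] (Schofield \cite[Thm.~7.4]{Schofield}) Let $\psi\neq 0$ be a rank function for $R$. Let $R'$ be the universal localization of $R$ at a set of maps $Z\to Z'$ between finitely generated projective modules. Suppose that, for each of these maps, $\psi(Z)=\psi(Z')$ and $\psi$ vanishes on the cokernel. Then $R'$ has a rank function $\psi'$ with $\psi'(R'\otimes_RY)=\psi(Y)$ for all finitely presented $Y$.
\item[(B)] (Malcolmson \cite{Malcolmson}) If $\psi(R)=1$, then there is a homomorphism from $R$ to a skew field $D$, generated as a skew field by the image, such that $\psi(Z)=\dim_D(D\otimes_RZ)$.
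\end{itemize}

Diagrams are the finitely presented modules over a finite dimensional path algebra. We shall define a rank function for this algebra.

\subsection{Markings}
Call a subdiagram $A\subseteq X(U)$
\begin{itemize}
\item \emph{thin} if $|A_{U'}|\leq a\dim U'$ for all $U'\subseteq U$,
\item \emph{thick} if $|A/A_{U'}|\geq2a\dim(U/U')$ for all $U'\subseteq U$.
\end{itemize}
By \eqref{eqSize}, the diagram $X(U)$ is thick.

Both properties are preserved by direct sums. To see this, let $A=A^1\oplus A^2\subseteq X(U^1\oplus U^2)$ and $U'\subseteq U^1\oplus U^2$. Put $U'_1=U'\cap U^1$, and let $U_2'$ be the projection of $U'$ to $U^2$. Then $\dim U'=\dim U_1'+\dim U_2'$ and $|A_{U'}|\leq|A^1_{U_1'}|+|A^2_{U_2'}|$. This implies both statements.

A \emph{marking} of a diagram $Z$ is a triple $(U,A,\phi)$, where $A\subseteq X(U)$ is thick and $\phi:A\to Z$ is a morphism with thin kernel. Its \emph{value} is the integer
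\[ \chi(Z)-\chi(A)+\dim U. \]
The trivial marking, with $U=0$, has value $\chi(Z)$. For every marking we have
\begin{equation}\label{eqMarkingBound}
|Z|\geq|A|-|\ker\phi|\geq a\dim U.
\end{equation}
So $\dim U$ and $|A|$ are bounded in terms of $Z$, and the values are bounded above. Define
\[ \psi(Z):=\text{the largest value of a marking of a quotient of }Z. \]
The zero quotient shows that $\psi(Z)\geq0$.

\begin{proposition}
The function $\psi$ is a rank function.
\end{proposition}
\begin{proof}
Clearly $\psi$ does not increase under passage to a quotient. Direct sums of markings are markings, so $\psi(Z_1\oplus Z_2)\geq\psi(Z_1)+\psi(Z_2)$. It remains to prove the upper bound for exact sequences. Every quotient of the middle term is an extension of a quotient of $Z_2$ by a quotient of $Z_1$. It therefore suffices to prove the following: if $Z_1\subseteq Z$, then the value of any marking $(U,A,\phi)$ of $Z$ is at most $\psi(Z_1)+\psi(Z/Z_1)$.

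Put $C:=\phi^{-1}(Z_1)$, so that $\ker\phi\subseteq C\subseteq A$. Choose a subrepresentation $U_1$ which maximizes $|C_{U_1}|-2a\dim U_1$. Among the subrepresentations containing $U_1$, choose $U_2$ so as to maximize $|C_{U_2}|-a\dim U_2$. These choices have three consequences.
\begin{enumerate}
\item The diagram $C_{U_1}\subseteq X(U_1)$ is thick.
\item The diagram $C/C_{U_2}\subseteq X(U/U_2)$ is thin.
\item The diagram $C_{U_2}/C_{U_1}\subseteq X(U_2/U_1)$ satisfies the hypotheses of Theorem \ref{thmExpansion}.
\end{enumerate}

By (1), the restriction of $\phi$ to $C_{U_1}$ is a marking of $Z_1$. Its value is
\[ \chi(Z_1)-\chi(C_{U_1})+\dim U_1. \]

Now consider the quotient $Z':=Z/(Z_1+\phi(A_{U_2}))$ of $Z/Z_1$. The image of $A_{U_2}$ in $Z/Z_1$ is isomorphic to $A_{U_2}/C_{U_2}$. Hence
\[ \chi(Z')=\chi(Z)-\chi(Z_1)-\chi(A_{U_2})+\chi(C_{U_2}). \]
The diagram $A/A_{U_2}\subseteq X(U/U_2)$ is thick. The morphism $A/A_{U_2}\to Z'$ induced by $\phi$ has kernel $(C+A_{U_2})/A_{U_2}=C/C_{U_2}$. By (2) this is a marking of $Z'$, with value
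\[ \chi(Z)-\chi(Z_1)+\chi(C_{U_2})-\chi(A)+\dim(U/U_2). \]

The sum of the two values is
\[ \bigl(\chi(Z)-\chi(A)+\dim U\bigr)+\bigl(\chi(C_{U_2}/C_{U_1})-\dim(U_2/U_1)\bigr). \]
The second summand is non-negative by (3) and Theorem \ref{thmExpansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSkewField}]
The identity of $X(U)$ is a marking, so $\psi(X(U))\geq\dim U$.

The indecomposable projective diagrams are as follows. The diagram $P^\circ$ has $\bbC$ at $\circ$ and zero elsewhere. The diagram $P^e$ has $\bbC$ at $e$ and $\bbC^2$ at $\circ$, and its two maps are the coordinate embeddings. These embeddings define two morphisms $P^\circ\to P^e$. Each cokernel has $\bbC$ at $e$ and at $\circ$, and one of its two maps is bijective.

All these diagrams satisfy $|Z|\leq1<a$. By \eqref{eqMarkingBound} their quotients have only the trivial marking, so $\psi$ is the maximum of $\chi$ over the quotients. Hence $\psi(P^\circ)=\psi(P^e)=1$, and $\psi$ vanishes on the cokernels.

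We may therefore apply (A) to these morphisms. The modules over the universal localization are the diagrams, of arbitrary dimension, in which all $i_e^\pm$ are bijective. Setting $t_e=i_e^-(i_e^+)^{-1}$ gives an equivalence with the category of $\bbC[\Phi]$-modules. Under this equivalence the localization functor becomes $\mathsf M$, because both are left adjoint to the inclusion into the category of all diagrams.

Thus $\bbC[\Phi]$ has a rank function $\psi'$ with $\psi'(\mathsf M(Z))=\psi(Z)$. Since $\mathsf M(P^\circ)=\bbC[\Phi]$, we have $\psi'(\bbC[\Phi])=1$. Now (B) provides $D$. The image of $\bbC$ is central, because the image of $\bbC[\Phi]$ generates $D$.
\end{proof}

\section{Application to hyperbolic 3-manifolds}\label{secApplication}

\subsection{Coefficients of rank one}
We keep $n$, $\Phi$ and $D$. Map $M_n$ to a wedge of circles by sending a collar $S_e\times[0,1]$ of each wall around the circle $t_e$, and the rest to the base point. This gives a homomorphism
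\[ \Gamma_n\longrightarrow\Phi\longrightarrow D^\times. \]
Right multiplication makes $D$ a representation of $\Gamma_n$ over $D$.

\begin{theorem}\label{thmRankOne}
Every congruence group $\Gamma'\subseteq\Gamma_n$ satisfies $b_1(\Gamma',D)\geq[\Gamma_n:\Gamma']$.
\end{theorem}
\begin{proof}
Put $U=\bbC[\Gamma_n/\Gamma']$. The spaces $X(U)_\circ$ and $X(U)_e$ are the complex first homology groups of the preimages of $N_n$ and $S_e$ in $\Gamma'\backslash\Hyp$. The local system $D$ is constant on the preimage of $N_n$, and crossing a wall over $S_e$ multiplies by $t_e$. The Mayer--Vietoris sequence contains
\[ \bigoplus_eD\otimes X(U)_e\longrightarrow D\otimes X(U)_\circ\longrightarrow H_1(\Gamma',D). \]
If the circles are suitably oriented, the first map is $1\otimes z\mapsto t_e\otimes i_e^+z-1\otimes i_e^-z$. So $D\otimes_{\bbC[\Phi]}\mathsf M(X(U))$ embeds in $H_1(\Gamma',D)$, and Theorem \ref{thmSkewField} applies.
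\end{proof}

\subsection{Arbitrary arithmetic groups}

\begin{maintheorem}
Let $Q$ be as in \ref{ssGroups}, and let $\Gamma\subset\SL_1(Q)$ be an arithmetic group. There are a division algebra $D$ over $\bbC$ and a representation $W$ of $\Gamma$ over $D$ such that
\[ b_1(\Gamma',W)\geq[\Gamma:\Gamma'] \]
for every congruence subgroup $\Gamma'\subseteq\Gamma$.
\end{maintheorem}
\begin{proof}
Choose $m\geq3$ such that $\Gamma(m)$ maps into $\Gamma_n$. The map is injective, since $-1\notin\Gamma(m)$. We regard $\Delta:=\Gamma\cap\Gamma(m)$ as a subgroup of $\Gamma_n$.

Let $\Delta'\subseteq\Delta$ contain $\Gamma\cap\Gamma(m')$, where $m$ divides $m'$. Then $\Gamma'':=\Delta'\Gamma(m')$ is a congruence group with $\Gamma''\cap\Delta=\Delta'$. The transfer shows that $H_1(\Delta',D)\to H_1(\Gamma'',D)$ is onto. Hence, by Theorem \ref{thmRankOne},
\[ b_1(\Delta',D)\geq[\Gamma_n:\Gamma'']\geq[\Delta:\Delta']. \]

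Now put $W:=D\otimes_{\bbZ[\Delta]}\bbZ[\Gamma]$. For a congruence subgroup $\Gamma'\subseteq\Gamma$, Mackey's formula and Shapiro's lemma give
\[ b_1(\Gamma',W)=\sum_{g\in\Delta\backslash\Gamma/\Gamma'}b_1(\Delta\cap g\Gamma'g^{-1},D)
\geq\sum_{g\in\Delta\backslash\Gamma/\Gamma'}[\Delta:\Delta\cap g\Gamma'g^{-1}]=[\Gamma:\Gamma'].\qedhere \]
\end{proof}

\begin{corollary}\label{corRank}
Let $\Gamma$ and $W$ be as in the Main Theorem, and put $\kappa:=1/\dim_DW$.
\begin{enumerate}
\item Every congruence subgroup $\Gamma'$ satisfies $d(\Gamma')\geq\kappa[\Gamma:\Gamma']$. More generally, the direct sum of $k$ copies of the augmentation ideal of $\bbZ[\Gamma']$ needs at least $\kappa k[\Gamma:\Gamma']$ generators.
\item There is a tower in which $b_1(\Gamma_i,W)/[\Gamma:\Gamma_i]$ and $d(\Gamma_i)/[\Gamma:\Gamma_i]$ tend to zero. In every congruence tower they are at least $1$ and $\kappa$, respectively.
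\item The group $\Gamma$ does not have fixed price.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $I$ be the augmentation ideal. It is generated by $d(\Gamma')$ elements, and $H_1(\Gamma',W)$ embeds in $W\otimes_{\bbZ[\Gamma']}I$. If $I^{\oplus k}$ has $r$ generators, then $k\,b_1(\Gamma',W)\leq r\dim_DW$.

(2) By the theorems of Agol \cite{Agol} and Wise \cite{Wise}, a finite cover of $\Gamma\backslash\Hyp$ fibres over the circle. Its cyclic covers have unbounded degree and boundedly many generators. The ratio $(d(\Gamma')-1)/[\Gamma:\Gamma']$ does not increase under passage to a subgroup of finite index. So we may take for $\Gamma_i$ the intersection of all subgroups of index at most $i$. The statement on congruence towers follows from the Main Theorem and (1).

(3) By \cite[Thm.~1]{AN}, the limit of $(d(\Gamma_i)-1)/[\Gamma:\Gamma_i]$ in a tower is one less than the cost of the free action of $\Gamma$ on $\varprojlim\Gamma/\Gamma_i$. By (2), two such actions have different costs.
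\end{proof}

\section{Appendix: The choice of a metric}\label{secAppendix}

\subsection{}
Let $U$ be a congruence representation of $\Gamma_n$, and let $\cH(U)$ be the space of $U$-valued harmonic $1$-forms on $\Gamma_n\backslash\Pi$. This space does not depend on a metric on $U$, and $\End_{\Gamma_n}(U)$ acts on it. An invariant metric on $U$ induces a metric on $\cH(U)$. The following lemma is proved by minimizing a function of Kempf--Ness type (cf.\ \cite{KN}, \cite{Forster}).

\begin{lemma}\label{lemMetric}
Let $0<c<c'$, and let $\mathcal S\subseteq\cH(U)$ be a subspace such that
\[ \dim(\mathcal S\cap\cH(U'))\leq c\dim U' \]
for all subrepresentations $U'\subseteq U$. Then $U$ has an invariant metric for which the projection $P$ onto $\mathcal S$ satisfies $\tr(Ph)\leq c'\tr_U(h)$ for all $h\geq0$ in $\End_{\Gamma_n}(U)$.
\end{lemma}
\begin{proof}
Fix an invariant metric, and consider the metrics $(g\,\cdot,\cdot)$ with $g\in\End_{\Gamma_n}(U)$ and $0<g\leq1$. Let $\omega$ be a unit vector in the top exterior power of $\mathcal S$. Let $\mathsf G(g)$ be its squared length in the metric defined by $g$. We claim that there is an $\epsilon>0$ with
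\begin{equation}\label{eqProper}
\mathsf G(g)\geq\epsilon\,(\det\nolimits_Ug)^c\qquad\text{for all such }g.
\end{equation}

Write $U=U_1\oplus\dots\oplus U_r$ as an orthogonal sum of irreducible representations on which $g$ acts by scalars $\lambda_1\leq\dots\leq\lambda_r\leq1$. Decompose $\omega$ into its components $\omega_{\mathbf d}\in\bigotimes_j\bigwedge^{d_j}\cH(U_j)$. Then
\[ \mathsf G(g)=\sum_{\mathbf d}\|\omega_{\mathbf d}\|^2\prod_j\lambda_j^{d_j}. \]
Call $\mathbf d$ admissible if $d_1+\dots+d_j\leq c\dim(U_1\oplus\dots\oplus U_j)$ for all $j$. For admissible $\mathbf d$, summation by parts gives $\prod_j\lambda_j^{d_j}\geq(\det_Ug)^c$.

Consider the index $\mathbf d$ with $d_1+\dots+d_j=\dim(\mathcal S\cap\cH(U_1\oplus\dots\oplus U_j))$ for all $j$. It is admissible by hypothesis. A basis of $\mathcal S$ adapted to this filtration shows that $\omega_{\mathbf d}\neq0$. So the sum of $\|\omega_{\mathbf d}\|^2$ over the admissible indices is a positive continuous function on the compact space of ordered orthogonal decompositions of $U$ into irreducibles. This proves \eqref{eqProper}.

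By \eqref{eqProper}, the function $\log\mathsf G(g)-c'\log\det_Ug$ tends to $+\infty$ as $\det_Ug\to0$. Hence it attains a minimum. Equip $U$ with the minimizing metric, and let $h\geq0$ with respect to it. For $t\geq0$ the metrics $(e^{-th}\cdot,\cdot)$ are smaller than the minimizing one, so they are among the competitors. The derivative of our function at $t=0$ is $-\tr(Ph)+c'\tr_U(h)$, and it must be non-negative.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M.~Ab\'ert and N.~Nikolov, \emph{Rank gradient, cost of groups and the rank versus Heegaard genus problem}, J. Eur. Math. Soc. \textbf{14} (2012), 1657--1677.

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BS} S.~Bergman and M.~Schiffer, \emph{Kernel functions and conformal mapping}, Compositio Math. \textbf{8} (1951), 205--249.

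\bibitem{BJ} J.~Boschheidgen and A.~Jaikin-Zapirain, \emph{Twisted $L^2$-Betti numbers of sofic groups}, arXiv:2201.03268.

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem{Chen} J.~G.~Chen, \emph{The $\mathbb F_p$-Singer conjecture for hyperbolic manifolds}, arXiv:2612.35185.

\bibitem{Clozel} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003), 297--328.

\bibitem{Forster} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.

\bibitem{Friedman} J.~Friedman, \emph{Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture}, Mem. Amer. Math. Soc. \textbf{233} (2015), no.~1100.

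\bibitem{HK} F.~Henneke and D.~Kielak, \emph{Agrarian and $L^2$-invariants}, Fund. Math. \textbf{255} (2021), 255--287.

\bibitem{Hru} E.~Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic \textbf{62} (1993), 147--166.

\bibitem{JZ} A.~Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. \textbf{29} (2019), 464--538.

\bibitem{Kazhdan} D.~Kazhdan, \emph{On arithmetic varieties}, Lie groups and their representations (Budapest, 1971), Halsted, New York, 1975, 151--217.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{KS} S.~Kionke and J.~Schwermer, \emph{On the growth of the first Betti number of arithmetic hyperbolic $3$-manifolds}, Groups Geom. Dyn. \textbf{9} (2015), 531--565.

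\bibitem{LL} J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{Lub} A.~Lubotzky, \emph{Free quotients and the first Betti number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996), 71--82.

\bibitem{LZ} A.~Lubotzky and E.~Zelmanov, \emph{Dimension expanders}, J. Algebra \textbf{319} (2008), 730--738.

\bibitem{Lueck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{MR} C.~Maclachlan and A.~W.~Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

\bibitem{Malcolmson} P.~Malcolmson, \emph{Determining homomorphisms to skew fields}, J. Algebra \textbf{64} (1980), 399--413.

\bibitem{Millson} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

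\bibitem{Schofield} A.~H.~Schofield, \emph{Representations of rings over skew fields}, London Math. Soc. Lecture Note Series 92, Cambridge University Press, 1985.

\bibitem{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}
\end{document}
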